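\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\trop}{trop}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
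\newtheorem{convention}[theorem]{Convention}
\numberwithin{equation}{section}

\begin{document}

\title[The fourth moment on supersingular isogeny graphs]{The Fourth Moment of Hecke Eigenfunctions on Supersingular Isogeny Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Hecke eigenfunction $\phi$ on the set of supersingular elliptic curves in characteristic $p$ satisfies $\norm{\phi}_4\le C\norm{\phi}_2$, where $C$ is an absolute constant. This solves the $L^4$-norm problem in the level aspect for forms of trivial weight on definite quaternion algebras of prime discriminant. The underlying inequality is explicit. It involves the logarithmic derivative of the adjoint $L$-function at $1$, and it allows any level structure prime to $p$.

It follows that the Hecke eigenvectors of supersingular isogeny graphs cannot concentrate on sets of small density. We also obtain the expected upper bound for a first moment of triple product $L$-functions of conductor $p^5$, over a family of about $p/12$ forms.
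\end{abstract}
\maketitle

\section{Introduction}

\subsection{Foreword}
Let $p$ be a prime, and let $S(p)$ be the set of isomorphism classes of supersingular elliptic curves over $\overline{\mathbb F}_p$. It has $p/12+O(1)$ elements, and we give it the probability measure proportional to $1/|\Aut E|$. For a prime $\ell\ne p$ put
\begin{equation*}
(T_\ell\phi)(E)=\sum_{C\subset E,\ |C|=\ell}\phi(E/C).
\end{equation*}
This is the adjacency operator of the supersingular $\ell$-isogeny graph, one of the standard examples of a Ramanujan graph \cite{Pi}. The $T_\ell$ commute, and their joint eigenfunctions are automorphic forms of trivial weight on the quaternion algebra ramified at $p$ and $\infty$. The non-constant ones correspond to the newforms $f$ of weight two on $\Gamma_0(p)$.

The $L^4$-norm problem asks whether every such eigenfunction satisfies
\begin{equation}\label{problem}
\norm{\phi}_4\ll_\varepsilon p^{\varepsilon}\norm{\phi}_2 .
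\end{equation}
This is a level aspect analog of a conjecture of Iwaniec and Sarnak \cite{IS}. By the formula of Gross and Kudla \cite{GK}, it is equivalent to the Lindel\"of hypothesis for $L(\frac12,f\times f\times h)$ on average over the newforms $h$ of weight two and level $p$. The family has size $\asymp p$, while the conductor is $p^5$.

In the spectral aspect the conductor is only the fourth power of the size of the family. There Ki \cite{Ki} proved the analog of \eqref{problem} on the modular surface, and Zhu \cite{Zhu} obtained an asymptotic formula. Fischer \cite{Fi} treated newforms whose level is a large power of a fixed odd prime. Much less has been published for prime level. Blomer \cite{Bl} proved the expected bound on average over Maass forms, and pointed to the fifth power as the obstacle for an individual form. Buttcane and Khan \cite{BK} bounded the $L^4$-norm of an individual holomorphic newform, with a loss of a power of the level.

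On $S(p)$, the best bound that we know of in the literature comes from the sup-norm. Improving on Blomer and Michel \cite{BM}, Khayutin, Nelson and Steiner \cite{KNS} showed $\norm{\phi}_\infty\ll p^{1/4+\varepsilon}\norm{\phi}_2$, which gives $\norm{\phi}_4\ll p^{1/8+\varepsilon}\norm{\phi}_2$. Their theorem is the input for the delocalization results of \cite{MDJ}, where these eigenvectors occur in a quantum algorithm for sampling supersingular curves. For exact averages of the triple product $L$-values over larger families, see Feigon and Whitehouse \cite{FW}.

\subsection{First results}

\begin{convention}\label{conv}
The following notation is in force everywhere.
\begin{itemize}
\item On a set of supersingular points, $\Vol$, $\int$ and $\norm{\cdot}_q$ refer to the probability measure.
\item $L$-functions do not include gamma factors, and their central point is $s=\frac12$.
\item Implied constants are absolute unless a subscript is shown.
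\end{itemize}
\end{convention}

\begin{theorem}\label{first}
There is an absolute constant $C$ such that, for every prime $p$ and every joint eigenfunction $\phi$ of the operators $T_\ell$ on $S(p)$,
\begin{equation*}
\norm{\phi}_4\le C\norm{\phi}_2 .
\end{equation*}
\end{theorem}

This proves \eqref{problem} without the factor $p^\varepsilon$. Since $\norm{\phi}_4\ge\norm{\phi}_2$, only the constant can be improved.

\begin{corollary}\label{deloc}
Let $\phi$ be as in Theorem \ref{first}, with $\norm{\phi}_2=1$. For every $U\subset S(p)$ we have
\begin{equation*}
\int_U|\phi|^2\ll \Vol(U)^{1/2}.
\end{equation*}
If $\phi$ is real and non-constant, then each of the sets $\{\phi\ge c\}$ and $\{\phi\le -c\}$ has measure at least $c$, where $c>0$ is absolute.
\end{corollary}

\begin{remark}
Taking $U$ to be a point gives $\norm{\phi}_\infty\ll p^{1/4}$, which recovers this case of \cite{KNS}. The second assertion shows that every eigenfunction is nonzero on a positive proportion of $S(p)$. See Martin and Wiebe \cite{MW} for conjectures and data on these zeros.
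\end{remark}

\begin{corollary}\label{triple}
Let $f$ and $g$ be newforms of weight two on $\Gamma_0(p)$, and let $h$ run over all such newforms. Then
\begin{equation*}
\sum_{h}\frac{L(\frac12,f\times g\times h)}{L(1,\Ad h)}\ll p\,L(1,\Ad f)L(1,\Ad g).
\end{equation*}
In particular $L(\frac12,f\times g\times h)\ll_\varepsilon p^{1+\varepsilon}$, whereas the convexity bound is $p^{5/4+\varepsilon}$.
\end{corollary}

\subsection{Level structures}\label{level}
Let $M\ge1$ be prime to $p$. Let $S(p,M)$ be the set of isomorphism classes of pairs $(E,\alpha)$, with $E$ supersingular and $\alpha:(\Z/M\Z)^2\to E[M]$ an isomorphism. We use the probability measure proportional to $1/|\Aut(E,\alpha)|$. For $\ell\nmid pM$ the operator $T_\ell$ is defined as before, with $\alpha$ carried along the isogeny.

By a \emph{Hecke eigenfunction} we mean an eigenfunction of all but finitely many $T_\ell$. As we recall in Section \ref{hecke}, there are two kinds. Those which factor through the Weil pairing have constant modulus. The others are called \emph{cuspidal}, and each of them determines a cuspidal automorphic representation $\sigma$ of $\GL_2$ over $\Q$.

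\begin{theorem}\label{main}
Let $\phi$ be a cuspidal Hecke eigenfunction on $S(p,M)$ with $\norm{\phi}_2=1$, and let $\sigma$ be the associated representation. Then
\begin{equation}\label{mainbound}
\norm{\phi}_4^4\le 9+\frac{12}{\log p}\Big(\log M+\frac{L'}{L}(1,\Ad\sigma)+O(\log\log 3pM)\Big).
\end{equation}
Consequently
\begin{equation}\label{mainbound2}
\norm{\phi}_4^4\ll 1+\frac{\log M}{\log p}.
\end{equation}
\end{theorem}

\begin{remark}
The function $\phi$ need not be a newform. It may be any vector of its Hecke eigenspace, with any central character. Functions with $\Gamma_0(M)$ or $\Gamma_1(M)$ level structure are included by pullback. The fourth moment is bounded as long as $M$ is at most a fixed power of $p$.
\end{remark}

\begin{remark}
One may also fix $p$. For $p=13$ there is a single supersingular curve, $S(13,M)$ is the group $\GL_2(\Z/M\Z)/\{\pm1\}$, and the isogeny graphs are Cayley graphs. On each Hecke eigenspace the $L^4$ and $L^2$ norms then agree up to a factor $O((\log 2M)^{1/4})$.
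\end{remark}

\subsection{Main term discussion}
The generalized Riemann hypothesis gives $\frac{L'}{L}(1,\Ad\sigma)\ll\log\log 3pM$; see \cite[Theorem 5.17]{IK}. Under that hypothesis, \eqref{mainbound} reads $\norm{\phi}_4^4\le 9+o(1)$ for fixed $M$. Unconditionally the logarithmic derivative is $O(\log pM)$, so it has to be kept in the main term.

The number $9$ arises as $12-3$. The $12$ measures how far the mass of a weight two form reaches into the cusp, once this mass is pushed down to level one. The $3$ comes from the unequal degrees of the $j$-invariant on the two components of $X_0(p)$ modulo $p$.

\subsection{Limitations}
A Gaussian model for the values of a real eigenfunction on $S(p)$ predicts $\norm{\phi}_4^4\to3$. We do not prove an asymptotic formula. Our argument discards a N\'eron--Tate height by positivity, and we expect that this height is not negligible. We also do not treat higher weights or composite discriminants. Finally, an eigenvector of a single $T_\ell$ with a multiple eigenvalue is covered only if it is a Hecke eigenfunction.

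\subsection{Strategy of the proof}
We do not estimate any central $L$-value. The supersingular points are the edges of the dual graph of a modular curve $X$ modulo $p$, so $|\phi|^2$ defines a measure on this graph. The Dirichlet energy of this measure, relative to a measure on the vertices, controls $\sum|\phi|^4$.

To bound the energy we make the measure global. The projector onto $\phi$, averaged with its complex conjugate, is a real linear combination of Hecke correspondences. It therefore defines a positive semidefinite N\'eron--Tate height on the Jacobian of $X$, and an adelic line bundle $\cL$ on $X$. The curvature of $\cL$ at $p$ is $|\phi|^2$, and its curvature at $\infty$ comes from a weight two form $F$ in $\sigma$. The arithmetic Hodge index theorem, applied to $\cL$ and the Weil height of $j$, gives the following inequality. Here $\mu_F$ is the $L^2$-mass of $F$, normalized to be a probability measure.

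\begin{proposition}\label{key}
Let $M\ge3$, let $\phi$ be as in Theorem \ref{main}, and let $F$ be the form of Lemma \ref{projector}. With $r=\frac{p-1}{p+1}$, we have
\begin{equation*}
\big(\norm{\phi}_4^4+3r^2\big)\log p\le 2r\int_{X(\C)}\log^+|j|\,d\mu_F .
\end{equation*}
\end{proposition}

The left side is quartic in the eigenfunction, but the right side is quadratic in $F$. The Rankin--Selberg method therefore applies to it.

\begin{proposition}\label{arch}
In the same notation,
\begin{equation*}
\int_{X(\C)}\log^+|j|\,d\mu_F\le 6\log pM+6\frac{L'}{L}(1,\Ad\sigma)+O(\log\log 3pM).
\end{equation*}
\end{proposition}

The ingredients have been used before for other purposes. Potential theory on reduction graphs was combined with the Hodge index theorem by Zhang \cite{Z1,Z3}, and de Jong \cite{dJ} used the positivity of N\'eron--Tate heights of cycles to bound Arakelov invariants of curves. Bounds for local energies in terms of heights underlie the quantitative equidistribution theorem of Favre and Rivera-Letelier \cite{FR}. Heights attached to endomorphisms of a Jacobian occur in quadratic Chabauty, and Lemma \ref{curvature}(c) below is close to a formula of Betts and Dogra \cite{BD}. The pushforward of $\mu_F$ to level one is studied for newforms by Nelson \cite{Ne}. The constant term at $s=1$ of a Rankin--Selberg integral appears in the Arakelov theory of modular curves in \cite{AU}. Pan and Young \cite[Section 7]{PY} trace the regularized mass of an Eisenstein series to lower level and expand at $s=1$, obtaining the logarithm of the level plus a logarithmic derivative. Section \ref{archsec} makes a computation of that kind for a cusp form.

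\subsection{Structure of the paper}
Section \ref{curves} collects what we need about modular curves and Hecke modules. Section \ref{bundles} constructs $\cL$ and computes its curvature. Proposition \ref{key} is proved in Section \ref{hodge}, and Proposition \ref{arch} in Section \ref{archsec}. The theorems and corollaries are deduced in Section \ref{end}.

\section{Modular curves and their supersingular points}\label{curves}

\begin{convention}
In Sections \ref{curves}--\ref{archsec} we assume $M\ge3$ and write $S=S(p,M)$, $n=|S|$ and $N=pM$. The pairs $(E,\alpha)$ then have no nontrivial automorphisms, so the measure on $S$ is uniform.
\end{convention}

\subsection{The curve}
Let $X$ be the smooth projective curve over $\Q$ that compactifies the moduli space of triples $(E,\alpha,C)$, where $\alpha$ is a full level $M$ structure and $C\subset E$ is a subgroup of order $p$. The Weil pairing makes $X$ a geometrically connected curve over $\Q(\mu_M)$. We view $X$ as a $\Q$-scheme. Thus $X_{\overline\Q}$ has one component for each primitive $M$-th root of unity, and degrees are summed over these components. For a place $v$ of $\Q$, let $X_v$ be the analytification of $X\otimes_\Q\C_v$, in the sense of Berkovich if $v$ is finite. We normalize $|\ell|_\ell=\ell^{-1}$.

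The map $j:X\to\mathbb P^1$ has degree $d=\frac{p+1}{2}|\GL_2(\Z/M\Z)|$. The mass formula $\sum_{E}|\Aut E|^{-1}=\frac{p-1}{24}$ gives $n=\frac{p-1}{24}|\GL_2(\Z/M\Z)|$. Hence
\begin{equation}\label{ratio}
\frac{12n}{d}=\frac{p-1}{p+1}=r .
\end{equation}

Let $J=\mathrm{Pic}^0_{X/\Q}$. Over $\overline\Q$ it is the product of the Jacobians of the components, and we write $\lambda:J\to J^\vee$ for its principal polarization. The Tate curve gives a cusp of $X$ with residue field $\Q(\mu_M)$. This cusp has exactly one geometric point on each component. Using these as base points, we get an Abel--Jacobi map $\iota:X\to J$ defined over $\Q$. By the Manin--Drinfeld theorem, $\iota$ sends every cusp to a torsion point.

\subsection{The reduction graph}\label{graph}
We use the model of $X$ over $\Z_p$ of Deligne and Rapoport \cite[V.1 and VI.6]{DR}; see also \cite[Chapter 13]{KM}. It is finite over the $j$-line. Its geometric special fiber is reduced, and consists of two copies of the modular curve of level $M$. These meet at the points of $S$, with local equation $xy=p$. The map $j$ has degree $dp/(p+1)$ on one copy, whose components we call \emph{of type $0$}. It has degree $d/(p+1)$ on the other, whose components we call \emph{of type $1$}.

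The dual graph $\Gamma$ has one vertex of each type for each primitive $M$-th root of unity $\zeta$. These two vertices are joined by the edges $e\in S$ with Weil pairing $\zeta$. Every edge has length one. We parametrize it by $t\in[0,1]$, so that $t$ equals the type at each end. The graph embeds in $X_p$ as a skeleton, with a retraction $\tau:X_p\to\Gamma$. The preimage of the open edge $e$ is an open annulus $U_e=\{|p|<|w|<1\}$, on which $t\circ\tau$ is the valuation of $w$. The group $\mathrm{Gal}(\overline\Q_p/\Q_p)$ preserves $\Gamma$ and $t$.

We identify $\C^S$ with the space of $1$-chains of $\Gamma$, with inner product $\langle a,b\rangle=\sum_e a(e)\overline{b(e)}$. Then $H_1(\Gamma,\C)$ consists of the functions with sum zero on each fiber of the Weil pairing. We write $\gamma_e$ for the orthogonal projection of the edge $e$ to $H_1(\Gamma,\R)$.

\subsection{Neighborhoods of the cusps}

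\begin{lemma}\label{discs}
For every prime $\ell$, the set $\{x\in X_\ell:|j(x)|_\ell>1\}$, with the cusps included, is a disjoint union of open discs.
\end{lemma}

\begin{proof}
The Tate parameter $q$ identifies $\{|j|_\ell>1\}\subset\mathbb P^1$ with the open unit disc. Put $q=w^N$. The $N$-torsion of $\mathbb G_m/q^\Z$ is generated by $\mu_N$ and $w$, so the covering $j$ splits over the punctured $w$-disc. Each component of our set is therefore the quotient of the $w$-disc by a subgroup of $\mu_N$. Such a quotient is an open disc.
\end{proof}

\subsection{Hecke modules}\label{hecke}
Let $\A^{\infty,p}$ be the ring of finite adeles away from $p$, and let $K\subset\GL_2(\A^{\infty,p})$ be the principal congruence subgroup of level $M$. Let $\cH$ be the $\Q$-algebra of double cosets $KgK$. It has the involution $(KgK)^*=Kg^{-1}K$, which we extend antilinearly to $\cH_\C$.

A double coset gives a correspondence $X\leftarrow X'\to X$ over $\Q$, where $X'$ is obtained by replacing $K$ with $K\cap gKg^{-1}$. Both maps extend to the models at $p$, are \'etale away from the cusps, and preserve the types of the components. In particular they map edges isometrically onto edges. By pullback and pushforward, $\cH$ acts on $\C^S$ and on
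\begin{equation*}
\Omega=H^0(X,\Omega^1)\otimes_\Q\C,\qquad \langle F_1,F_2\rangle=\frac i2\int_{X(\C)}F_1\wedge\overline{F_2}.
\end{equation*}
On both spaces $h^*$ is the adjoint of $h$. For a unit vector $F\in\Omega$ we put $\mu_F=\frac i2F\wedge\overline F$.

Let $\sigma$ run over the unitary cuspidal representations of $\GL_2(\A)$ whose archimedean component is the discrete series of weight two with trivial central character. Let $V_\sigma$ be the space of $K$-fixed vectors in $\sigma^{\infty,p}$. When it is nonzero, $V_\sigma$ is an irreducible $\cH_\C$-module, and by strong multiplicity one it determines $\sigma$. If $I\subset\GL_2(\Z_p)$ is the Iwahori subgroup, then
\begin{equation}\label{omega}
\Omega\cong\bigoplus_\sigma V_\sigma\otimes\sigma_p^{I}.
\end{equation}

Deuring's correspondence identifies $S$ with $B^\times\backslash (B\otimes\A^\infty)^\times/\mathfrak o_p^\times K$. Here $B$ is the quaternion algebra ramified at $p$ and $\infty$, and $\mathfrak o_p$ is the maximal order of $B\otimes\Q_p$. The characters of the reduced norm span the functions of the Weil pairing. For their orthogonal complement, the Jacquet--Langlands correspondence \cite{JL} gives
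\begin{equation}\label{jl}
H_1(\Gamma,\C)\cong\sideset{}{'}\bigoplus_{\sigma} V_\sigma ,
\end{equation}
where the sum is restricted to those $\sigma$ for which $\sigma_p$ is an unramified twist of the Steinberg representation. For these $\sigma$ we have $\dim\sigma_p^I=1$, so $V_\sigma$ occurs exactly once in \eqref{omega}. The usual choices of normalization differ by replacing $\sigma$ with its contragredient. This preserves both lists of representations, and it preserves $\Ad\sigma$.

By Rankin--Selberg theory, $\sigma$ is determined by the eigenvalues of almost all $T_\ell$. These have modulus at most $2\sqrt\ell$. On the characters of the reduced norm, the eigenvalues are $\chi(\ell)(\ell+1)$ for distinct Dirichlet characters $\chi$ modulo $M$. Hence a Hecke eigenfunction is either a multiple of one such character, or lies in a single summand $V_\sigma$ of \eqref{jl}. This is the dichotomy of Section \ref{level}.

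We write $P_a$ for the orthogonal projector onto the line spanned by a vector $a$. Let $F\mapsto F^c$ be the complex conjugation of $\Omega$ given by its $\Q$-structure. It is antiunitary, and complex conjugation on $X(\C)$ carries $\mu_F$ to $\mu_{F^c}$.

\begin{lemma}\label{projector}
Let $\phi$ be a cuspidal Hecke eigenfunction, with representation $\sigma$. There are a unit vector $F$ in the $\sigma$-summand of $\Omega$, and an element $h_\phi=h_\phi^*$ of $\cH_\R$, such that $h_\phi$ acts as
\begin{equation*}
\tfrac12(P_\phi+P_{\overline\phi})\ \text{ on }\C^S,\qquad \tfrac12(P_F+P_{F^c})\ \text{ on }\Omega .
\end{equation*}
\end{lemma}

\begin{proof}
The module $\C^S\oplus\Omega$ is semisimple and finite-dimensional. So $\cH_\C$ maps onto the product of the endomorphism algebras of its distinct irreducible constituents. Choose $a\in\cH_\C$ that acts as $P_\phi$ on $V_\sigma\subset\C^S$, and as zero on every constituent not isomorphic to $V_\sigma$. Then $a^*$ acts in the same way, so we may assume $a=a^*$. Since $V_\sigma$ occurs once in $\Omega$, the element $a$ acts on $\Omega$ as a self-adjoint idempotent of rank one, say $P_F$.

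Both actions are defined over $\Q$. Hence the element $\overline a$ with conjugate coefficients acts as $P_{\overline\phi}$ and as $P_{F^c}$. Take $h_\phi=\frac12(a+\overline a)$.
\end{proof}

\section{Adelic line bundles}\label{bundles}

\subsection{Intersection numbers}
By an \emph{adelic line bundle} we mean a real linear combination of line bundles on $X$ with integrable adelic metrics, in the sense of Zhang \cite{Z2}. We use additive notation. Such a bundle $\cL$ has a height $\mathrm{ht}_\cL$ on divisors, and there is a symmetric bilinear intersection pairing $\cL\cdot\cL'$. Both are normalized as on an arithmetic surface over $\Z$.

At each place there is a curvature measure $\mu_{\cL,v}$ on $X_v$, defined for finite $v$ by Chambert-Loir \cite{CL}. It is linear in $\cL$, is invariant under the local Galois group, and has total mass $\deg\cL$. It is positive when the metric is semipositive. If the metric comes from a model with reduced special fiber, then $\mu_{\cL,v}$ is the sum of the point masses attached to the components, each weighted by the degree of the bundle on that component.

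We need the following four facts.

\begin{proposition}\label{facts}
\begin{enumerate}
\item[(a)] \textup{(\cite{Th}, \cite{Z1})} Let $s$ be a nowhere vanishing analytic section of a metrized line bundle $\cL$ on an open subset of $X_\ell$. On that subset $\mu_{\cL,\ell}$ is the Laplacian of $-\log\norm{s}_\ell$. In particular it vanishes if $\norm{s}_\ell$ is constant. If $\ell=p$ and $-\log\norm{s}_p=(g\circ\tau)\log p$, with $g$ continuous and smooth on each edge, then it equals $g''dt$ on the edges, and its mass at a vertex is the sum of the outgoing slopes of $g$.
\item[(b)] \textup{(\cite{CT})} If $s$ is a nonzero rational section of a metrized line bundle $\cL'$, then
\begin{equation*}
\cL\cdot\cL'=\mathrm{ht}_\cL(\operatorname{div}s)-\sum_v\int_{X_v}\log\norm{s}_v\,d\mu_{\cL,v}.
\end{equation*}
\item[(c)] \textup{(\cite[Theorem 1.10]{Z2})} If $\cL$ is a line bundle of positive degree with a semipositive adelic metric, and $\mathrm{ht}_\cL\ge0$ on all closed points, then $\cL\cdot\cL\ge0$.
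\item[(d)] \textup{(Hodge index theorem \cite{Fa,Hr,YZ})} If $\deg\cD=0$, then $\cD\cdot\cD\le0$.
\end{enumerate}
\end{proposition}

These are applied to $X$ as a geometrically connected curve over $\Q(\mu_M)$. Part (d) holds with real coefficients, because a real combination of degree zero is a limit of rational combinations of degree zero of the same bundles.

\subsection{Canonical metrics and uniformization}
A symmetric line bundle $\cN$ on $J$, rigidified at the origin, has a canonical adelic metric \cite{Z2}. The metric is compatible with tensor products, and its height is the N\'eron--Tate height of $\cN$. If $\cN$ is ample, then the metric is semipositive and the height is nonnegative.

At a prime $\ell$ the metric is described by Raynaud's uniformization over $\C_\ell$. Write $J^{\mathrm{an}}=\mathcal G/\Lambda$, where the universal cover $\mathcal G$ is an extension
\begin{equation*}
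1\to\mathbb T\to\mathcal G\to A\to0
\end{equation*}
of an abelian variety with good reduction by a torus. Let $Y$ be the character group of $\mathbb T$. The extension is locally trivial on the formal model of $A$. The valuations of the torus coordinates define a map $\trop:\mathcal G\to\Hom(Y,\R)$, which identifies $\Lambda\otimes\R$ with $\Hom(Y,\R)$. The period lattice of $J^\vee$ is $Y$, so the homomorphism $J\to J^\vee$ attached to $\cN$ induces a map $\varphi_\cN:\Lambda\to Y$.

\begin{proposition}\label{unif}
\begin{enumerate}
\item[(a)] \textup{(\cite{BL}, \cite[Section 4]{Gu})} The pullback of $\cN$ to $\mathcal G$ is isomorphic to the pullback of a line bundle on the formal model of $A$. If $\norm{\cdot}_0$ is the resulting model metric, then
\begin{equation*}
-\log\norm{\cdot}_{\mathrm{can}}=-\log\norm{\cdot}_0+(Q\circ\trop)\log\ell ,
\end{equation*}
where $Q$ is a quadratic polynomial with Hessian $(x,y)\mapsto y(\varphi_\cN(x))$.
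\item[(b)] \textup{(\cite[Theorem 1.3]{BR})} For $\ell=p$, the map $\iota$ identifies $H_1(\Gamma,\Z)$ with $\Lambda$, and the bilinear form on $\Lambda$ defined by the polarization $\lambda$ is $\langle\cdot,\cdot\rangle$. The map $X_p\to H_1(\Gamma,\R)/\Lambda$ induced by $\trop\circ\,\iota$ is $\tau$ followed by the tropical Abel--Jacobi map. Its derivative along the edge $e$ is $\gamma_e$.
\end{enumerate}
\end{proposition}

Part (b) is stated in \cite{BR} for connected curves, and we apply it to each component.

\subsection{Line bundles attached to Hecke operators}
Let $h=h^*\in\cH$ have integer coefficients. The correspondence $h$ induces $u_h\in\End_\Q(J)$, and $u_h$ is fixed by the Rosati involution. If $\mathcal P$ is the Poincar\'e bundle on $J\times J^\vee$, put
\begin{equation*}
\cN_h=(\mathrm{id},\lambda\circ u_h)^*\mathcal P,\qquad \cL_h=\tfrac12\iota^*\cN_h .
\end{equation*}
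The bundle $\cN_h$ is symmetric and rigidified, and its associated homomorphism $J\to J^\vee$ is $2\lambda\circ u_h$. It is ample if $h$ is positive definite on $\Omega$. We give $\cN_h$ its canonical metric. The map $h\mapsto\cL_h$ is additive, and we extend it $\R$-linearly to all self-adjoint $h\in\cH_\R$.

\begin{lemma}\label{curvature}
Let $h\in\cH_\R$ be self-adjoint.
\begin{enumerate}
\item[(a)] We have $\mu_{\cL_h,\infty}=\frac i2\sum_k (hF_k)\wedge\overline{F_k}$, where $(F_k)$ is any orthonormal basis of $\Omega$.
\item[(b)] For every prime $\ell$, the measure $\mu_{\cL_h,\ell}$ vanishes on every open disc in $X_\ell$.
\item[(c)] The restriction of $\mu_{\cL_h,p}$ to $U_e$ is the measure $\langle h\gamma_e,\gamma_e\rangle\,dt$ on the edge $e$.
\end{enumerate}
\end{lemma}

\begin{proof}
By linearity we may assume that $h$ has integer coefficients.

At $\infty$, the curvature of a canonical metric is the translation invariant form in the first Chern class. For $\lambda$ this form is $\frac i2\sum F_k\wedge\overline{F_k}$, with the $F_k$ viewed as invariant differentials on $J$. For $\lambda\circ u_h$ it is $\frac i2\sum(u_h^*F_k)\wedge\overline{F_k}$. Since $h=h^*$, the pullback $u_h^*$ acts on $\Omega$ as $h$. This proves (a).

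Now let $U\subset X_\ell$ be an open disc or an open annulus. It is contractible, so $\iota|_U$ lifts to a map $\tilde\iota:U\to\mathcal G$. We claim that the composite $U\to A$ has constant reduction. Exhaust $U$ by closed discs or closed annuli. On each of these, the map extends to a formal model whose special fiber is connected and has rational components. Any map from such a curve to an abelian variety is constant, and the claim follows.

The image of $U$ in $A$ therefore lies over a formal open set on which the torus extension and the line bundle of Proposition \ref{unif}(a) are both trivial. So $\iota^*\cN_h$ has a nowhere vanishing section $s$ on $U$ with
\begin{equation*}
-\log\norm{s}_\ell=Q(\trop\circ\,\tilde\iota)\log\ell ,
\end{equation*}
and the coordinates of $\trop\circ\,\tilde\iota$ are valuations of units on $U$. A unit on an open disc has constant absolute value. Proposition \ref{facts}(a) now gives (b).

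For (c), take $\ell=p$ and $U=U_e$. By Proposition \ref{unif}(b), we have $\trop\circ\,\tilde\iota=x_0+t\gamma_e$ for some $x_0$. It remains to find the Hessian of $Q$. For each of the two maps $X'\to X$ in a Hecke correspondence, pushforward on Jacobians induces pushforward of cycles on the period lattices. Pullback on Jacobians is the dual homomorphism, so it induces the adjoint map. All edges have length one, so the adjoint is pullback of cycles. Thus $u_h$ acts on $\Lambda=H_1(\Gamma,\Z)$ as $h$ acts on $\C^S$, and the Hessian of $Q$ is $2\langle hx,y\rangle$. The second derivative of $\frac12Q(x_0+t\gamma_e)$ is $\langle h\gamma_e,\gamma_e\rangle$, and (c) follows from Proposition \ref{facts}(a).
\end{proof}

\subsection{The line bundle of an eigenfunction}
Let $\phi$ be a cuspidal Hecke eigenfunction with $\norm{\phi}_2=1$. Put
\begin{equation}\label{m}
m(e)=\frac{|\phi(e)|^2}{n},\qquad\text{so that}\qquad \sum_{e\in S}m(e)=1,\qquad \sum_{e\in S}m(e)^2=\frac{\norm{\phi}_4^4}{n}.
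\end{equation}

\begin{proposition}\label{L}
Let $h_\phi$ and $F$ be as in Lemma \ref{projector}, and let $\cL=\cL_{h_\phi}$. Then
\begin{enumerate}
\item[(a)] $\mu_{\cL,\infty}=\frac12(\mu_F+\mu_{F^c})$, and $\deg\cL=1$;
\item[(b)] $\mathrm{ht}_\cL$ vanishes at every cusp;
\item[(c)] $\cL\cdot\cL\ge0$;
\item[(d)] $\mu_{\cL,p}$ is supported on $\Gamma$, has no atoms, and equals $m(e)\,dt$ on the edge $e$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (a) follows from Lemma \ref{curvature}(a). Part (b) holds because $\iota$ sends cusps to torsion points, where every N\'eron--Tate height vanishes.

The element $h_\phi$ is positive semidefinite on $\Omega$. Add a small positive multiple of the identity to it, and then perturb the coefficients. In this way we write $h_\phi$ as a limit of self-adjoint elements $h_k\in\cH$ that are positive definite on $\Omega$ and lie in a fixed finite-dimensional subspace. A positive multiple of $\cL_{h_k}$ is the pullback of a symmetric ample bundle with its canonical metric. Hence $\mu_{\cL_{h_k},p}\ge0$, and $\cL_{h_k}\cdot\cL_{h_k}\ge0$ by Proposition \ref{facts}(c). These two expressions are respectively linear and quadratic in $h_k$. Passing to the limit, we get (c) and also $\mu_{\cL,p}\ge0$.

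On $\C^S$, the operator $h_\phi$ is self-adjoint with image in $H_1(\Gamma,\C)$. Therefore
\begin{equation*}
\langle h_\phi\gamma_e,\gamma_e\rangle=\langle h_\phi e,e\rangle=\frac{|\phi(e)|^2}{\langle\phi,\phi\rangle}=m(e).
\end{equation*}
By Lemma \ref{curvature}(c), the restriction of $\mu_{\cL,p}$ to $U_e$ is $m(e)\,dt$. By \eqref{m}, these restrictions already have total mass $1=\deg\cL$. Since $\mu_{\cL,p}$ is positive, it has no other mass. This proves (d).
\end{proof}

\section{The Hodge index inequality}\label{hodge}
In this section we prove Proposition \ref{key}.

\subsection{Comparison with the Weil height}
Let $\cW=j^*\cO(1)$, and let $s_\infty$ be its section with divisor $j^*(\infty)$. We metrize $\cW$ by $-\log\norm{s_\infty}_v=\log^+|j|_v$ at every place. It is semipositive of degree $d$. Its metric at $p$ comes from the Deligne--Rapoport model. By Section \ref{graph}, the measure $d^{-1}\mu_{\cW,p}$ is supported on the vertices of $\Gamma$, and
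\begin{equation}\label{typeone}
d^{-1}\mu_{\cW,p}(\{\text{vertices of type }1\})=\frac1{p+1}.
\end{equation}

\begin{lemma}\label{LW}
We have $\cW\cdot\cW=0$ and $\cL\cdot\cW=\int_{X(\C)}\log^+|j|\,d\mu_F$.
\end{lemma}

\begin{proof}
Apply Proposition \ref{facts}(b) to $s_\infty$, whose divisor is supported on the cusps. The Weil height of $\infty$ is zero, and each $\mu_{\cW,v}$ is supported on $\{|j|_v=1\}$. This gives $\cW\cdot\cW=0$.

For $\cL\cdot\cW$, the height term vanishes by Proposition \ref{L}(b). The integral at each finite place vanishes by Lemma \ref{discs} and Lemma \ref{curvature}(b). At $\infty$ we use Proposition \ref{L}(a). Complex conjugation preserves $|j|$, so $\mu_F$ and $\mu_{F^c}$ contribute equally.
\end{proof}

The bundle $\cD=\cL-d^{-1}\cW$ has degree zero. By Proposition \ref{L}(c) and Lemma \ref{LW},
\begin{equation}\label{Dsquare}
-\cD\cdot\cD=-\cL\cdot\cL+\frac2d\,\cL\cdot\cW\le\frac2d\int_{X(\C)}\log^+|j|\,d\mu_F .
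\end{equation}

\subsection{A test function on the graph}
Let $c=r/(2n)$. Define $\psi:\Gamma\to\R$ on the edge $e$ by
\begin{equation*}
\psi(t)=\tfrac12m(e)\,t(1-t)+ct .
\end{equation*}
It equals $0$ at the vertices of type $0$ and $c$ at those of type $1$, so it is continuous. It is invariant under $\mathrm{Gal}(\overline\Q_p/\Q_p)$, because $t$ and the measure $\mu_{\cL,p}=m(e)\,dt$ are.

Let $\cO(\psi)$ be the trivial line bundle with $-\log\norm{1}_p=(\psi\circ\tau)\log p$, and with $\norm{1}_v=1$ for $v\ne p$. This metric is integrable. Indeed, $-\psi$ is convex on each edge with bounded slopes, and $\mu_{\cW,p}$ has positive mass at every vertex. Piecewise linear approximation then shows that $a\cW-\cO(\psi)$ is semipositive for large $a$.

Proposition \ref{facts}(a) and (b), with an integration by parts on each edge, give
\begin{equation*}
\cD\cdot\cO(\psi)=\log p\int_\Gamma\psi\,d\mu_{\cD,p},\qquad
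\cO(\psi)\cdot\cO(\psi)=-\log p\int_\Gamma\psi'(t)^2\,dt .
\end{equation*}
Put $\Sigma=\sum_em(e)^2$. By Proposition \ref{L}(d) and \eqref{typeone},
\begin{equation*}
\int_\Gamma\psi\,d\mu_{\cD,p}=\frac{\Sigma}{12}+\frac c2-\frac c{p+1}=\frac\Sigma{12}+\frac{cr}2 .
\end{equation*}
Since $\psi'(t)=m(e)(\frac12-t)+c$ on $e$, we also have
\begin{equation*}
\int_\Gamma\psi'(t)^2\,dt=\frac\Sigma{12}+nc^2 .
\end{equation*}
Using \eqref{m} and the value of $c$, we conclude that
\begin{equation}\label{energy}
2\,\cD\cdot\cO(\psi)+\cO(\psi)\cdot\cO(\psi)=\Big(\frac\Sigma{12}+cr-nc^2\Big)\log p=\frac{\norm{\phi}_4^4+3r^2}{12n}\log p .
\end{equation}

\begin{proof}[Proof of Proposition \ref{key}]
The bundle $\cD+\cO(\psi)$ has degree zero, so its self-intersection is at most zero by Proposition \ref{facts}(d). Hence \eqref{energy} is at most $-\cD\cdot\cD$. Apply \eqref{Dsquare}, multiply by $12n$, and use \eqref{ratio}.
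\end{proof}

\section{Estimation of the archimedean integral}\label{archsec}
In this section we prove Proposition \ref{arch}. Recall that $N=pM\ge6$. The representation $\sigma$ comes from a holomorphic form of weight two, so it is tempered at every place.

\subsection{Preparation}

\begin{lemma}\label{logder}
We have $\frac{L'}{L}(1,\Ad\sigma)\ll\log N$.
\end{lemma}

\begin{proof}
Since $\sigma_p$ is a twist of the Steinberg representation, $\sigma$ is not dihedral. Thus $\Ad\sigma$ is a self-dual cuspidal representation of $\GL_3$, by \cite{GJ}. Its archimedean component is fixed. Its conductor is $N^{O(1)}$, because that of $\sigma$ divides $pM^2$. The standard zero-free region \cite[Theorem 5.42]{IK} applies, and there is no exceptional zero by \cite[Appendix]{HL} and \cite{Ba}. Hence every nontrivial zero $\rho$ satisfies $|1-\rho|\gg1/\log N$.

For real $s\in[1,2]$, the Hadamard product gives
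\begin{equation}\label{hadamard}
\frac{L'}{L}(s,\Ad\sigma)=\sum_\rho\Re\frac1{s-\rho}+O(\log N).
\end{equation}
Let $s_0=1+1/\log N$. At $s=s_0$ the left side is $O(\log N)$ by temperedness, so the sum is $O(\log N)$ as well. Since $|s_0-\rho|\ll|1-\rho|$, we have
\begin{equation*}
0\le\Re\frac1{1-\rho}\ll\Re\frac1{s_0-\rho}.
\end{equation*}
The lemma follows from \eqref{hadamard} at $s=1$.
\end{proof}

\subsection{The mass at level one}
Let $\nu$ be the pushforward of $\mu_F$ to $\mathrm{SL}_2(\Z)\backslash\mathbb H$. We regard it as a probability measure on the standard fundamental domain $\mathcal F$. Its density decays rapidly in the cusp. The Eisenstein series $E(z,s)=\sum_{\gamma}(\operatorname{Im}\gamma z)^s$ of level one has the Laurent expansion
\begin{equation*}
E(z,s)=\frac{3/\pi}{s-1}+G(z)+\cdots .
\end{equation*}
The Fourier expansions of $E$ and $j$ show that, for $z=x+iy\in\mathcal F$,
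\begin{equation}\label{growth}
G(z)=y-\frac3\pi\log y+O(1),\qquad \log^+|j(z)|=2\pi y+O(1).
\end{equation}

\begin{lemma}\label{RS}
We have
\begin{equation*}
\frac\pi3\int G\,d\nu\le\log N+\frac{L'}{L}(1,\Ad\sigma)+O(\log\log3N).
\end{equation*}
\end{lemma}

\begin{proof}
Put $R(s)=\int E(z,s)\,d\nu(z)$. The left side of the lemma is the logarithmic derivative of $(s-1)R(s)$ at $s=1$.

Let $\Phi\in\sigma$ be the adelic cusp form attached to $F$. Let $W$ be its Whittaker function for the standard character $\mathbf e$ of $\A/\Q$. The measure $\mu_F$ is proportional to $|\Phi|^2dg$. Unfolding the Eisenstein series gives, for $\Re s>1$,
\begin{equation*}
R(s)=c_1\int_{\GL_2(\widehat\Z)}\int_{\A^\times}\big|W\big((\begin{smallmatrix}y&0\\0&1\end{smallmatrix})k\big)\big|^2\,|y|^{s-1}\,d^\times y\,dk ,
\end{equation*}
with $c_1>0$ independent of $s$.

Write $\Q_N=\prod_{\ell\mid N}\Q_\ell$ and $\Z_N=\prod_{\ell\mid N}\Z_\ell$. The function $W$ is the product of the lowest weight vector at $\infty$, the spherical vectors at the primes $\ell\nmid N$, and a function $W_N$ on $\GL_2(\Q_N)$. The archimedean and unramified integrals are the classical ones, and so
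\begin{equation}\label{factor}
R(s)=c_2\,\frac{\Gamma(s+1)}{(4\pi)^{s}}\,\frac{\zeta^{(N)}(s)L^{(N)}(s,\Ad\sigma)}{\zeta^{(N)}(2s)}\,Z(s).
\end{equation}
Here the superscript removes the Euler factors at the primes dividing $N$, and
\begin{equation*}
Z(s)=\int_{\GL_2(\Z_N)}\int_{\Q_N^\times}\big|W_N\big((\begin{smallmatrix}y&0\\0&1\end{smallmatrix})k\big)\big|^2\,|y|^{s-1}\,d^\times y\,dk .
\end{equation*}
By temperedness this integral converges for $\Re s>0$.

We do not need to evaluate $Z(s)$. The function $W_N$ is right invariant under the principal congruence subgroup of level $N$, which is normal in $\GL_2(\Z_N)$. Hence, for $x\in N\Z_N$ and $k\in\GL_2(\Z_N)$,
\begin{equation*}
W_N\big((\begin{smallmatrix}y&0\\0&1\end{smallmatrix})k\big)
=W_N\big((\begin{smallmatrix}y&0\\0&1\end{smallmatrix})(\begin{smallmatrix}1&x\\0&1\end{smallmatrix})k\big)
=\mathbf e(xy)\,W_N\big((\begin{smallmatrix}y&0\\0&1\end{smallmatrix})k\big).
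\end{equation*}
So the integrand vanishes unless $y\in N^{-1}\Z_N$, and then $|y|\le N$. The ratio $Z'(1)/Z(1)$ is the mean of $\log|y|$ for a probability measure on this set. Therefore
\begin{equation*}
\frac{Z'}{Z}(1)\le\log N .
\end{equation*}

Now multiply \eqref{factor} by $s-1$ and take the logarithmic derivative at $s=1$. The archimedean factor, $(s-1)\zeta(s)$ and $\zeta(2s)$ contribute $O(1)$. By temperedness, the missing Euler factors contribute $O(\sum_{\ell\mid N}\ell^{-1}\log\ell)$, which is $O(\log\log3N)$. The remaining terms are $\frac{L'}{L}(1,\Ad\sigma)$ and $\frac{Z'}{Z}(1)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{arch}]
Let $\overline y=\int_{\mathcal F}y\,d\nu$. It is finite and at least $\sqrt3/2$. By \eqref{growth} and Jensen's inequality,
\begin{equation*}
\overline y-\frac3\pi\log\overline y\le\int G\,d\nu+O(1).
\end{equation*}
Lemmas \ref{logder} and \ref{RS} bound the right side from above by $O(\log N)$. Hence $\overline y\ll\log N$, and the same inequality then gives $\overline y\le\int G\,d\nu+O(\log\log3N)$. By \eqref{growth} again,
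\begin{equation*}
\int_{X(\C)}\log^+|j|\,d\mu_F=2\pi\overline y+O(1)\le6\cdot\frac\pi3\int G\,d\nu+O(\log\log3N).
\end{equation*}
Lemma \ref{RS} completes the proof.
\end{proof}

\section{The fourth moment and its consequences}\label{end}

\subsection{Proof of Theorems \ref{main} and \ref{first}}
If $M\mid M'$, the map $S(p,M')\to S(p,M)$ preserves the probability measures. Pullback along it preserves Hecke eigenfunctions and their representations. If $M\le2$ we may therefore replace $M$ by $3M$ or $4M$, whichever is prime to $p$. This changes $\log M$ by $O(1)$, so we may assume $M\ge3$.

The integral in Proposition \ref{key} is nonnegative and $r\le1$. Propositions \ref{key} and \ref{arch} thus give
\begin{equation*}
\norm{\phi}_4^4+3r^2\le\frac{12}{\log p}\Big(\log p+\log M+\frac{L'}{L}(1,\Ad\sigma)+O(\log\log3pM)\Big).
\end{equation*}
Since $r^2=1+O(1/p)$, this is \eqref{mainbound}. Lemma \ref{logder} then gives \eqref{mainbound2}. Theorem \ref{first} is the case $M=1$, as it is trivial for constant functions. \qed

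\subsection{Proof of Corollary \ref{deloc}}
Put $\kappa=\norm{\phi}_4^4$, so that $1\le\kappa\ll1$. By Cauchy--Schwarz, $\int_U|\phi|^2\le(\kappa\Vol U)^{1/2}$.

Suppose that $\phi$ is real and non-constant, so that $\int\phi=0$. H\"older's inequality gives $1\le\norm{\phi}_1^{2/3}\kappa^{1/3}$. With $\delta=\frac14\kappa^{-1/2}$, we get
\begin{equation*}
2\delta\le\tfrac12\norm{\phi}_1=\int\max(\phi,0)\le\delta+\Vol(\{\phi\ge\delta\})^{1/2}.
\end{equation*}
Thus $\Vol(\{\phi\ge\delta\})\ge\delta^2$. The same argument applies to $-\phi$. \qed

\subsection{Proof of Corollary \ref{triple}}
For each newform $h$, let $\phi_h$ be the corresponding real eigenfunction on $S(p)$ with $\norm{\phi_h}_2=1$. These functions are orthonormal. We use the formula of Gross and Kudla \cite[Corollary 11.3]{GK} (see also \cite{FW}), together with the standard estimate
\begin{equation*}
\int_{\Gamma_0(p)\backslash\mathbb H}|h(z)|^2\,dx\,dy\asymp p\,L(1,\Ad h).
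\end{equation*}
In our normalization they give
\begin{equation*}
\Big(\int\phi_f\phi_g\phi_h\Big)^2\asymp\frac{L(\frac12,f\times g\times h)}{p\,L(1,\Ad f)L(1,\Ad g)L(1,\Ad h)},
\end{equation*}
where both sides vanish when the root number is $-1$. By Bessel's inequality and Theorem \ref{first},
\begin{equation*}
\sum_h\Big(\int\phi_f\phi_g\phi_h\Big)^2\le\norm{\phi_f\phi_g}_2^2\le\norm{\phi_f}_4^2\norm{\phi_g}_4^2\ll1 .
\end{equation*}
This proves the bound for the moment. Its terms are nonnegative, and each adjoint value is $O_\varepsilon(p^\varepsilon)$, so the individual bound follows. \qed

\end{document}
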